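# The geometry of finite topology quasi-Bryant surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We show that the uniqueness of the horosphere, proved by Collin, Hauswirth and Rosenberg [CHR] for the equation $H=1$ in $\mathbb H^3$, does not need an equation. A properly embedded plane with $H\ge1$ is a horosphere unless it has a point where both principal curvatures exceed one. Uniqueness also holds for every special Weingarten equation that is satisfied by horospheres and keeps $H$ away from zero. In all these cases a properly embedded annular end converges to one point at infinity, and its hyperbolic Gauss map converges to the same point.

*Definition.* An oriented $C^2$ surface in $\mathbb H^3$, with principal curvatures $k_1\ge k_2$ and $H=(k_1+k_2)/2$, is *quasi-Bryant* if, for some constant $\Lambda\ge1$,
$$k_2\le1\le k_1,\qquad H\ge 1/\Lambda,\qquad H\ge1-\Lambda(k_1-1)^2. \tag{1}$$

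The class contains every surface with $k_2\le1\le H$, and so every surface with $H\geq 1$ and nonpositive Gauss curvature. Bryant surfaces ($H=1$) and flat surfaces are among these. It also contains the solutions of
$$H=f(H^2-k_1k_2),\qquad f\in C^1[0,\infty),\quad 4s f'(s)^2<1,\quad f(0)=1,\quad \inf f>0. \tag{2}$$

Our main results are Theorems 2, 3 and 5. The first two describe annular ends. The third says that a properly embedded quasi-Bryant surface of finite topology with one end is a horosphere. For equation (2), it follows that surfaces of finite topology with two ends are rotational, and those with three ends have a plane of symmetry.

When there are compact spheres among the solutions, annular ends were studied by Meeks [Me], by Korevaar, Kusner and Solomon [KKS], and in $\mathbb H^3$ in [KKMS]. Rosenberg and Sa Earp [RS], and later Aledo, Espinar and Gálvez [AEG], carried part of this theory to Weingarten surfaces. These arguments use the spheres as barriers.

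In the critical case the spheres become horospheres. The proof in [CHR] then rests on Bryant's holomorphic representation [Br], on the construction of stable surfaces with prescribed boundary, and on their curvature estimates. None of these is available under (1), or for a general equation (2). The other results in the critical case that we know of assume more: a prescribed asymptotic boundary [dCL], [LR], convexity $k_2\ge1$ [Cu], or an equation with a holomorphic representation [GMM].

We keep two ideas from [CHR]: the study of the intersection with a tangent horosphere, and a linking argument that goes back to [Me] and [KKS]. The main new ingredient is an intersection theorem in the spirit of Frankel [Fr]. It says that two nonempty sets in a half-space must meet if their boundaries satisfy (1) for the outer normal. This replaces the stable surfaces, and for $H=1$ it gives an elementary proof of the nondensity theorem of [CHR].

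The uniqueness theorem is special to surfaces. For each $n\ge3$ we construct a properly embedded copy of $\mathbb R^n$ in $\mathbb H^{n+1}$ with $H=1$ that is not a horosphere. Stable examples for $n\ge4$ appear in [SB], where it is also shown that there are no stable ones for $n=3$. Our example settles that remaining dimension.

Section 2 fixes notation and tests the hypotheses on examples. Section 3 treats the tangent horoball, and Section 4 contains the intersection theorem. In Section 5 we prove that the convergent rays of an annular end all have the same limit. Section 6 deduces the convergence of the end and of its Gauss map, and Section 7 gives the global results. The hypersurfaces are constructed in the appendix.

## 2. The curvature conditions

We use the model $\mathbb H^3=\{(x,t):x\in\mathbb R^2,\ t>0\}$ and call $\{t=0\}$ the *floor*. Let $N$ be the unit normal of a surface, $\nu=N/t$ its Euclidean unit normal, and $\kappa_i$ its Euclidean principal curvatures. Then
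$$k_i=t\kappa_i+\nu_3. \tag{3}$$

The *tangent horoball* $B(q)$ is the closed horoball whose boundary passes through $q$ with inner normal $N(q)$. Its center $G(q)$ is the hyperbolic Gauss map. If $\nu_3=1$, then $G(q)=\infty$. Otherwise $B(q)$ is a Euclidean ball of radius $t/(1-\nu_3)$ resting on the floor.

By (1), $k_1=1$ forces $k_2=1$. Thus $k_2<1$ implies $k_1>1$.

To see that (2) implies (1), put $\sigma=(k_1-k_2)/2$. Then $k_1=f(\sigma^2)+\sigma$ increases with $\sigma$ and $k_2=f(\sigma^2)-\sigma$ decreases, both starting at $1$. For small $\sigma$ we have $k_1-1\ge\sigma/2$ and $H\ge1-C\sigma^2$. For the other values of $\sigma$, the number $k_1-1$ is bounded away from zero. So (1) holds with $\Lambda$ large.

*Remark 1.* The inequalities $k_2\le1\le H$ have no slack. Equidistant planes have $k_1=k_2$ less than one and arbitrarily close to one. The smoothed boundary of a large tubular neighborhood of a geodesic ray has $H>1$ and $k_2\le1+\varepsilon$.

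The last inequality in (1) cannot be omitted either. Take a Euclidean circular cone of half-angle $\alpha<\pi/2$, tangent to the floor along a ruling, and remove that ruling. This is a properly embedded plane. Its inscribed spheres are horospheres, so for the inner normal $k_1=1$, $k_2=\nu_3<1$ and $H\ge\sin^2\alpha$. We do not know whether the bound $H\ge1/\Lambda$ is needed.

## 3. The tangent horoball

In this section $M$ is a connected, properly embedded quasi-Bryant surface, possibly with compact boundary. When one horoball $B$ is under discussion, we choose coordinates so that $B=\{t\ge t_0\}$. Lemmas 1–3 adapt the arguments of [CHR, §3].

**Lemma 1.** *Let $\Sigma\subset M$ be compact. A closed ball or horoball that contains $\Sigma\cap\partial M$ and the frontier of $\Sigma$ in $M$ contains $\Sigma$.*

*Proof.* Suppose this fails for a ball. Then the distance from its center has a local maximum at an interior point of $M$, where $M$ touches a sphere from inside. According to the direction of $N$, either $k_2>1$ or $k_1<-1$. Both contradict (1).

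For a horoball, note that any compact subset of it lies in a ball contained in a slightly larger horoball. ∎

A *cap* in a horoball $B$ is a component $C$ of $M\cap\operatorname{int}B$ whose closure is compact and disjoint from $\partial M$. It separates $\operatorname{int}B$ into two components. Exactly one of them is bounded in the Euclidean sense, and we call it $Q(C)$.

**Lemma 2.** *Along a cap $C$, the normal $N$ points into $Q(C)$.*

*Proof.* For $T$ large, the point of $\overline C$ farthest from $(0,-T)$ in the Euclidean metric lies above $t_0$, and so belongs to $C$. At this point the Euclidean curvatures for the normal pointing out of $Q(C)$ are negative. If $N$ were that normal, (3) would give $k_1<1$. ∎

Suppose that $k_2(q)<1$ at an interior point $q$, and let $B=B(q)$. Near $q$, the surface is a graph $t=u(x)$ with $N$ pointing up. By (3), $u$ has a nondegenerate saddle at $q$. So two short arcs $\alpha,\beta\subset M$ cross at $q$, with $\alpha-\{q\}\subset\operatorname{int}B$ and $\beta-\{q\}$ outside $B$. Let $C_+$ and $C_-$ be the components of $M\cap\operatorname{int}B$ containing the two halves of $\alpha-\{q\}$.

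**Lemma 3.**

(a) *If $C_+=C_-$, there is a Jordan curve in $(C_+\cup\{q\})\cap\operatorname{int}M$ such that $M$ has points outside $B$ on each side of it.*

(b) *If $C_+\ne C_-$ and $C_+$ is a cap, then $C_-\subset Q(C_+)$, and $C_-$ is not a cap.*

*Proof.* For (a), close up $\alpha$ inside $C_+$. The two halves of $\beta$ lie on opposite sides of the resulting curve.

For (b), consider the points near $q$ with $t>\max(u(x),t_0)$. They form a connected set disjoint from $M$. By Lemma 2, this set lies in $Q(C_+)$. Its closure contains points of $C_-$, and $C_-$ is connected and disjoint from $C_+$. Hence $C_-\subset Q(C_+)$.

If $C_-$ were also a cap, its highest point would be strictly lower than that of $C_+$. Exchanging the two caps gives the opposite inequality. ∎

The next lemma deals with the points where $k_2=1$.

**Lemma 4.** *Let $B$ be a horoball and let $O\subset\operatorname{int}M$ be compact. Suppose that $S=\{p\in O:B(p)=B\}$ is nonempty and contained in the interior of $O$. Then every neighborhood of $S$ contains a point where $k_2<1$.*

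*Proof.* Otherwise $\kappa_i\ge(1-\nu_3)/t\ge0$ near $S$. Near each point of $S$, the surface is then the graph of a convex function with minimum $t_0$. So $t\ge t_0$ on a neighborhood of $S$, with equality only on $S$.

The frontier of a small compact neighborhood of $S$ therefore lies in a horoball $\{t\ge t_1\}$ with $t_1>t_0$. This contradicts Lemma 1. ∎

Let $K(q)$ be the component of $M\cap B(q)$ that contains $q$.

**Proposition 1.** *If $K(q)$ is compact, it is not contained in an open disk of $\operatorname{int}M$.*

*Proof.* Suppose it lies in such a disk $D$. As a compact component of $M\cap B(q)$, it has a compact neighborhood $O\subset D$ whose frontier misses $B(q)$.

By Lemma 4, there is $p\in O$ with $k_2(p)<1$ and with $B(p)$ so close to $B(q)$ that it also misses the frontier of $O$. The components $C_\pm$ at $p$ lie in $O$, so they are caps. By Lemma 3(b), they coincide.

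The curve given by Lemma 3(a) lies in $B(p)$ and bounds a disk in $D$. This disk has points outside $B(p)$, contrary to Lemma 1. ∎

## 4. Concave sets in a half-space

Let $U\subset\mathbb H^3$ be open. A relatively closed set $A\subset U$ is *concave* if it is a $C^2$ domain whose boundary in $U$ satisfies (1) for the normal pointing out of $A$. The exterior of a horoball is an example. We write $\overline A$ for the closure of $A$ in $\{t\ge0\}$. In this section, constants depend only on $\Lambda$.

**Lemma 5.** *Suppose that, near one of its points, a concave set lies below a graph $t=u(x)$ passing through that point. If $X=u|D^2u|+|Du|^2\le1$ there, then*
$$u\Delta u-|Du|^2\ge-C_0X^2 .$$

*Proof.* By (3), the shape operator of the graph for the upward normal is
$$I+uD^2u-\tfrac12|Du|^2I+O(X^2).$$
The shape operator of the boundary of the concave set is no larger. Hence
$$0\le k_1-1\le CX,\qquad 2H\le2+u\Delta u-|Du|^2+CX^2 .$$
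Now apply the last inequality in (1). ∎

**Lemma 6.** *There is $R_0$ with the following property. Let $A$ be concave in the Euclidean half-ball $\{|p|<R\}$, where $R\ge R_0$. If $\overline A$ misses the floor disk $\{|x|\le1\}$, then $A$ misses the box $\{|x|\le2,\ t\le1\}$.*

*Proof.* Consider the regions $\{|x|^2+t^2-1\le2ht\}$ for $h\le R/3$. They increase with $h$, lie in the half-ball, and meet the floor in the unit disk. They miss $A$ when $h$ is very negative. Their boundaries have principal curvatures $h/\sqrt{1+h^2}<1$, so a first contact with $A$ would contradict $k_1\ge1$. Thus
$$|x|^2+t^2-1>2Rt/3\quad\text{on }A.$$
In the box $\Pi=\{|x|\le3,\ t\le1\}$, the points of $A$ therefore have $r=|x|>1$ and $t<14/R$.

Let $L$ be a large constant, chosen below, and take $R_0=200L$. Suppose that $A\cap\Pi$ has a point with $r\le2$. Set
$$F=-\frac1r-\varepsilon\log t-Lt .$$
For small $\varepsilon>0$ we have $F<-5/12$ at that point, while $F>-5/12$ on $A\cap\Pi\cap\{r=3\}$. Also $F\to\infty$ as $t\to0$. So $F$ has a minimum on $A\cap\Pi$ at a point with $1<r<3$ and $t<1$.

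Near this point, $A$ lies below a level set $t=u(r)$ of $F$. Write $\theta=u'$. Differentiating the level set equation twice gives
$$\theta=\frac1{r^2(\varepsilon/t+L)}\in(0,1/L],\qquad tu''=-\frac{2t\theta}r+\theta^2-Lr^2\theta^3 .$$
Consequently
$$u\Delta u-|Du|^2=-\frac{t\theta}r-Lr^2\theta^3,\qquad X\le C(t\theta+\theta^2).$$
For $L$ large, Lemma 5 applies and yields
$$t\theta/3+L\theta^3\le C(t^2\theta^2+\theta^4).$$
Since $t\le1$ and $\theta\le1/L$, this is false when $L$ is large. ∎

**Proposition 2.** *A nonempty concave set in a hyperbolic half-space $U$ accumulates at every point of the open disk at infinity of $U$.*

*Proof.* Take $U$ to be a Euclidean half-ball. Let $\Omega$ be the set of points of its open floor disk that are not in $\overline A$.

Suppose that $a\in\Omega$ and that the half-ball of radius $R$ about $a$ lies in $U$. By Lemma 6 and scaling, if $\Omega$ contains the closed disk of radius $r\le R/R_0$ about $a$, it contains the one of radius $3r/2$. Hence it contains the disk of radius $R/R_0$. So $\Omega$ is both open and closed in the floor disk.

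If $\Omega$ were the whole disk, expanding concentric hemispheres would have a first contact with $A$ at a point of $\mathbb H^3$. There $k_1\le0$, which is impossible. ∎

We next study the distance from a concave set. Fix $\rho>0$, and put $\tau=\tanh\rho$ and $y=\coth\rho-1$. If $k_1\le\coth\rho$, the principal curvatures of the parallel surface at distance $\rho$ in the direction of $N$ are
$$\mu_i=\frac{k_i-\tau}{1-k_i\tau},$$
where $\mu_1=+\infty$ is allowed. Define
$$\omega(\rho)=\min\{\coth2\rho,\ (1+2\Lambda)\,y(1+y)\}.$$

**Lemma 7.** *If (1) holds and $k_1\le\coth\rho$, then $\mu_2\ge-\omega(\rho)$ and $\mu_1+\mu_2\ge c_1$, where $c_1>0$ does not depend on $\rho$.*

*Proof.* Since $H>0$, we have $k_2\ge-\coth\rho$, which gives $\mu_2\ge-\coth2\rho$. Also $k_2\ge1-y-2\Lambda y^2$ and $\tau\le1-y+y^2$. Therefore
$$k_2-\tau\ge-(1+2\Lambda)y^2,\qquad 1-k_2\tau\ge1-\tau=\frac y{1+y}.$$
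This proves the first bound.

As $\mu_1\ge1$, it follows that $\mu_1+\mu_2\ge1/2$ for large $\rho$. For the remaining values of $\rho$ we may assume that $\mu_1$ is finite. The inequalities $k_2\le1\le k_1$ give $1+k_1k_2\le2H$, and so
$$\mu_1+\mu_2=\frac{2H(1+\tau^2)-2\tau(1+k_1k_2)}{1-2H\tau+k_1k_2\tau^2}\ge\frac{2H(1-\tau)^2}{1-\tau^2}\ge\frac2\Lambda e^{-2\rho}.\qquad ∎$$

Define $\Psi$ by
$$\Psi(0)=0,\qquad \Psi'(\rho)=\exp\int_\rho^\infty\omega .$$
Near zero $\Psi'=O(\rho^{-1/2})$, and at infinity $\Psi'-1=O(e^{-2\rho})$. Thus
$$\Psi'\ge1,\qquad\Psi''=-\omega\Psi',\qquad\rho\le\Psi(\rho)\le\rho+C_1 .$$

**Lemma 8.** *Let $A_1,A_2$ be disjoint concave sets in a half-space $U$, and let $d$ be the distance from the plane bounding $U$. Then*
$$\operatorname{dist}(q,A_1)\ge d(q)-C_1-1\qquad\text{for all }q\in A_2 .$$

*Proof.* Let $\rho=\operatorname{dist}(\cdot,A_1)$. Suppose that $d_0-\rho_0>C_1+1$ at a point $q_0\in A_2$, where the subscript denotes the value at $q_0$. For small $\varepsilon>0$, the function
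$$F=\Psi(\rho)+2e^{(d_0-d)/2}+\varepsilon\log\cosh\operatorname{dist}(\cdot,q_0)$$
is proper on $A_2\cap\{d\ge1\}$. Let $q$ be a minimum point.

We have $F(q)\le F(q_0)$ and $2e^{s/2}\ge2+s$. Hence, at $q$,
$$d-\rho\ge d_0-\rho_0-C_1>1 .$$
So $q$ is a local minimum of $F$ on $A_2$. Moreover $\rho(q)>0$ is realized at a point $p\in\partial A_1$ inside $U$, and $k_1(p)\le\coth\rho(q)$.

Since $\rho$ need not be smooth, we use support functions, as in Calabi [Ca]. For $\eta>0$, take a small smooth surface inside $A_1$, tangent to $\partial A_1$ at $p$, with principal curvatures $k_i(p)-\eta$. Its normal distance function $\rho_\eta$ is smooth near $q$, and $\rho_\eta\ge\rho$ with equality at $q$. Replacing $\rho$ by $\rho_\eta$ gives a smooth function $F_\eta$ with the same local minimum. The gradient of $\rho_\eta$ at $q$ does not depend on $\eta$.

There is a plane $T$ at $q$, independent of $\eta$, such that
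$$dF_\eta|_T=0,\qquad\operatorname{tr}_T\operatorname{Hess}F_\eta\ge0. \tag{4}$$
If $q$ is interior to $A_2$, any plane works. Otherwise take the tangent plane of $\partial A_2$. In that case $\nabla F_\eta=-\lambda N$ with $\lambda\ge0$, and the trace is at least $2\lambda H\ge0$.

Let $\theta\in[0,\pi/2]$ be the angle between $\nabla\rho_\eta$ and the normal line of $T$. The eigenvalues of $\operatorname{Hess}\rho_\eta$ are $0,-\mu_1^\eta,-\mu_2^\eta$, where $\mu_i^\eta\to\mu_i$ as $\eta\to0$. By Lemma 7,
$$\operatorname{tr}_T\operatorname{Hess}\Psi(\rho_\eta)\le-\Psi'\big[(\mu_1^\eta+\mu_2^\eta)\cos^2\theta+(\mu_2^\eta+\omega)\sin^2\theta\big]\le-c_1\cos^2\theta+o(1).$$

The second term of $F$ has gradient of length $\beta=e^{(d_0-d)/2}$. If $g$ is the hyperbolic metric, then $\operatorname{Hess}d=\tanh d\,(g-\nabla d\otimes\nabla d)$. Since $d>1$, the trace over $T$ of the Hessian of this term is at most
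$$\beta\left(\tfrac12-\tanh d\right)\le-\beta/4 .$$
The third term has gradient of length at most $\varepsilon$, and Hessian at most $\varepsilon g$.

Letting $\eta\to0$ in (4), we obtain
$$\sin\theta\le\beta+\varepsilon,\qquad c_1\cos^2\theta+\beta/4\le2\varepsilon .$$
These inequalities are incompatible when $\varepsilon$ is small. ∎

**Proposition 3.** *Two nonempty concave sets in a hyperbolic half-space intersect.*

*Proof.* Take the half-space to be the unit half-ball, and suppose that $A_1$ and $A_2$ are disjoint. By Proposition 2, $A_1$ contains points $p=(a,h)$ with $|a|<1/2$ and $h$ arbitrarily small. By the same proposition, there are points $q\in A_2$ tending to $(a,0)$. For these points,
$$\operatorname{dist}(q,p)-d(q)\longrightarrow\log\frac h{1-|a|^2}.$$
For small $h$ this contradicts Lemma 8. ∎

## 5. The limit of a proper ray

From now on, $E$ is a properly embedded quasi-Bryant annular end, homeomorphic to $S^1\times[0,\infty)$.

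Let $Z$ be a closed ball containing $\partial E$ in its interior. By Lemma 1, $E-Z$ has no bounded component. Since $E$ has one end, $E-Z$ is connected. It therefore separates the simply connected manifold $\mathbb H^3-Z$ into two components. We denote by $W_E$ the one into which $N$ points.

**Theorem 1.** *Two proper rays in $E$ cannot converge to distinct points at infinity.*

*Proof.* Suppose they do, and take the limits to be $0$ and $\infty$. From the two rays we obtain a properly embedded, piecewise smooth line $\gamma\subset\operatorname{int}E$ with these limits. It divides $E$ into a half-plane $E_1$ and a surface $E_2$ containing $\partial E$.

Let $\Gamma$ be the unit circle in the floor. Let $T$ be the set of points of $\mathbb H^3$ at Euclidean distance less than $r_0$ from $\Gamma$, with $r_0$ so small that $T$ misses $\gamma\cup Z$. A horizontal circle $\delta\subset T$ above $\Gamma$ has linking number $\pm1$ with $\gamma$. Its intersection number with $E_1$ is thus $\pm1$.

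Pass to the infinite cyclic cover $\widetilde T$ of $T$. It is simply connected, and the lifts $\widetilde E_i$ of $E_i\cap T$ have no boundary in it. So there are locally constant functions
$$\chi_i:\widetilde T-\widetilde E_i\to\mathbb Z$$
that increase by one on crossing $\widetilde E_i$ in the direction of $N$. We normalize them so that $\chi_1+\chi_2$ is the indicator function of the lift of $W_E$. In particular, $\chi_1+\chi_2\in\{0,1\}$.

Let $A_1$ and $A_2$ be the closures in $\widetilde T$ of $\{\chi_1\le0\}$ and $\{\chi_2\le-1\}$. The boundary of $A_i$ is a union of components of $\widetilde E_i$, and $N$ points out of $A_i$ along it. Thus both sets are concave.

They are disjoint. Indeed, $\chi_1\le0$ and $\chi_2\le-1$ cannot hold at the same point, and near any point at least one of the two functions is constant.

They are also nonempty. One turn around $\delta$ changes $\chi_1$ by $\pm1$, so $\chi_1$ takes every integer value, and $\chi_1\ge2$ implies $\chi_2\le-1$.

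Now $\widetilde T$ is the union of the lifted half-balls of radius $r_0$ centered along $\Gamma$. If $A_i$ meets one of them, Proposition 2 shows that it meets all the nearby ones. It therefore meets all of them. So $A_1$ and $A_2$ meet the same half-ball, contrary to Proposition 3. ∎

**Corollary 1.** *There is at most one ideal point $\xi_0$ for which some horoball centered at $\xi_0$ meets $E$ in a set with a noncompact component.*

*Proof.* Cover such a component by a locally finite family of small disks of $E$ that meet it and lie in a slightly larger horoball. An infinite chain of distinct disks from this family contains a proper ray. This ray converges to the center of the horoball. Apply Theorem 1. ∎

## 6. Convergence of an annular end and of its Gauss map

We say that a sequence of horoballs *diverges* if it eventually misses each compact set.

**Lemma 9.** *One of the following holds.*

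(i) *Some compact set meets every tangent horoball of $E$.*

(ii) *There are compact sets $V_n\subset E$ containing $\partial E$ and exhausting $E$, whose frontiers in $E$ lie in a divergent sequence of horoballs $B_n$.*

*Proof.* Assume that (i) fails. For a compact set $Z\supset\partial E$, the set
$$Y=\{q\in E:B(q)\cap Z=\emptyset\}$$
is then open and nonempty.

The map $G$ cannot be constant on $Y$. If it were, each component of $Y$ would lie in a horosphere, and $B(q)$ would be constant on its closure. That component would be open and closed in $E$, although $Y$ misses $\partial E$.

Hence there are points $q_n$ such that $B_n=B(q_n)$ diverges and $G(q_n)$ is not the point $\xi_0$ of Corollary 1. The set $K(q_n)$ is compact and misses $\partial E$.

It must separate $\partial E$ from the end. Otherwise, removing from $\operatorname{int}E$ a proper arc that runs from $\partial E$ to infinity and avoids $K(q_n)$ would leave an open disk containing $K(q_n)$, contrary to Proposition 1. Let $V_n$ be the closure of the component of $E-K(q_n)$ containing $\partial E$. ∎

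**Theorem 2.** *The asymptotic boundary of a properly embedded quasi-Bryant annular end $E$ is a single point $\eta$. In case (i) of Lemma 9, $W_E$ contains a horoball centered at $\eta$. In case (ii), $E$ is contained in a horoball centered at $\eta$.*

*Proof.* In case (ii), let $B_n'$ be the smallest horoball concentric with $B_n$ that contains $\partial E$. For large $n$ it contains $B_n$, and so it contains $V_n$ by Lemma 1. A subsequence of the $B_n'$ converges to a horoball containing $E$. This proves the theorem in this case.

In case (i), let $\eta$ be any point of $\partial_\infty E$, and place it at the origin of the floor. The tangent horoballs all reach a fixed height. Their Euclidean radii are therefore bounded below, which means that
$$1-\nu_3\le Ct\quad\text{on }E.$$
In a small box $\{|x|<r,\ t<r\}$, the normal is thus nearly vertical and points up. An upward vertical segment in the box enters $W_E$ each time it crosses $E$, so it crosses at most once. It follows that, in the box, $E$ is a graph $t=u(x)$ over an open set $\Omega$, and
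$$|D\sqrt u\,|\le C'. \tag{5}$$
Note that $0\notin\Omega$, since $E$ accumulates at the origin.

Take $(x_0,t_0)\in E$ close to the origin, and follow the segment from $x_0$ to $0$ until its first point $x_1\notin\Omega$. By (5), its lift to $E$ stays well inside the box, and $u$ has a limit at $x_1$. This limit is zero, because $E$ is closed. The lift is therefore a proper ray converging to $(x_1,0)$.

We have found rays with limits arbitrarily close to $\eta$. By Theorem 1, these limits are all equal, and hence equal to $\eta$. Since $\eta\in\partial_\infty E$ was arbitrary, Theorem 1 also shows that $\partial_\infty E=\{\eta\}$.

Finally, $x_1=0$ in the construction above, so (5) gives $u(x)\le C'^2|x|^2$ near the origin. A small horoball centered at $\eta$ thus misses $E$ and lies above the graph. It is contained in $W_E$. ∎

**Theorem 3.** *With the notation of Theorem 2, $G(q)\to\eta$ as $q$ diverges in $E$.*

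*Proof.* Suppose that $q_n$ diverges and $G(q_n)\to\xi\ne\eta$. Since $q_n\to\eta$, the horoballs $B_n=B(q_n)$ eventually contain any given compact set. Also $E\cap B_n$ is compact for large $n$. By Lemma 4 we may change the points $q_n$, keeping these properties of the horoballs and their centers, so that $k_2(q_n)<1$.

Fix $p_0\in\partial E$, and let $\sigma_n$ be the geodesic ray from $p_0$ to $G(q_n)$. These rays stay away from $\eta$. So there is a compact subannulus $E_0\supset\partial E$ containing $\sigma_n\cap E$ for all large $n$.

Fix $n$ so large that $E_0\subset\operatorname{int}B_n$. Let $C_0$ be the component of $E\cap\operatorname{int}B_n$ containing $E_0$. All the other components are caps. Consider the components $C_\pm$ at $q_n$.

If $C_+=C_-$, the curve of Lemma 3(a) bounds either a disk or, together with $\partial E$, an annulus. This domain has its boundary in $B_n$ and has points outside $B_n$, contrary to Lemma 1.

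If $C_+\ne C_-$, Lemma 3(b) shows that one of them is a cap $C$, that the other is $C_0$, and that $C_0\subset Q(C)$. But $\sigma_n$ starts in $C_0$ and runs to the center of $B_n$ inside $\operatorname{int}B_n$ without meeting $C$. So $C_0$ lies on the unbounded side of $C$, a contradiction. ∎

## 7. Surfaces of finite topology

In this section $M$ is a connected, properly embedded quasi-Bryant surface without boundary. We denote by $W$ the component of $\mathbb H^3-M$ into which $N$ points. The next lemma extends the half-space theorem of Rodriguez and Rosenberg [RR], and its proof is of the same kind.

**Lemma 10.** *If $W$ contains a horoball, then $M$ is a horosphere.*

*Proof.* Put the center of the horoball at $\infty$. Let $A=\mathbb H^3-W$, and normalize so that $\sup_At=1$. If $A$ contains the plane $\{t=1\}$, then $M$ is this plane.

Otherwise, after a horizontal translation, there are $r_1,s>0$ such that $t\le1-2s$ on $A\cap\{|x|\le r_1\}$. Write $r=|x|$ and $\varphi=\log r-1/r$, so that $\Delta\varphi=-r^{-3}$. The function
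$$F=\varepsilon\varphi-\log t$$
is proper and bounded below on $A\cap\{r\ge r_1\}$. Since $A$ has a point with $t>1-s$, the minimum of $F$ is not on $\{r=r_1\}$ when $\varepsilon$ is small.

At the minimum, $A$ lies below a graph $u=ce^{\varepsilon\varphi}$, with $u\le1$ at the point of contact. There
$$u\Delta u-|Du|^2=-\varepsilon u^2r^{-3},\qquad X\le C\varepsilon u^2r^{-2},$$
where $C$ depends only on $r_1$. This contradicts Lemma 5 for small $\varepsilon$. ∎

**Theorem 4.** *If $M$ is not a horosphere, every annular end of $M$ is in case (ii) of Lemma 9, and so lies in a horoball.*

*Proof.* Suppose that an annular end $E$ is in case (i). By Theorem 2, $W_E$ contains a horoball. In view of Lemma 10, it suffices to show that $M$ misses $W_E$, for then $W_E\subset W$.

Let $R$ be the component of $W_E-M$ adjacent to $E-Z$. It lies in $W$. If $R\ne W_E$, then $R$ is also adjacent to another component $S$ of $M-Z$, and $N$ points into $R$ along $S$.

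Each of $E-Z$ and $S$ separates $\mathbb H^3-Z$. Their closed sides that do not contain $R$ are disjoint concave sets, and both are unbounded by Lemma 1. By Proposition 2, both accumulate at every ideal point. This contradicts Proposition 3. ∎

**Theorem 5.** *A properly embedded quasi-Bryant surface of finite topology with one end is a horosphere. In particular, this holds for a properly embedded plane with $k_2\le1\le H$.*

*Proof.* Write $M=M_0\cup E$, where $M_0$ is compact and $E$ is an annular end. If $M$ is not a horosphere, then $E$ is in case (ii) by Theorem 4. The compact set $M_0\cup V_n$ has its frontier in $B_n$. So Lemma 1 gives $M_0\subset B_n$ for every $n$. This is impossible, since the $B_n$ diverge. ∎

**Corollary 2.** *If $M$ has finite topology and $m$ ends, then $\partial_\infty M$ has at most $m$ points. The map $G$ extends continuously to the closed surface obtained by adding a point at each end.*

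This follows from Theorems 2 and 3.

**Corollary 3.** *Let $M$ be a connected, properly embedded solution of (2) with finite topology. If $M$ has one end, it is a horosphere. If it has two ends, it is a surface of revolution. If it has three ends, it has a plane of symmetry.*

*Proof.* The first statement is Theorem 5. In the other cases, Corollary 2 gives a plane $P$ with $\partial_\infty M\subset\partial_\infty P$. We apply the reflection argument of Levitt and Rosenberg [LR], which uses only the maximum principle.

Let $P_s$ be the planes orthogonal to a geodesic perpendicular to $P=P_0$. For $s\ne0$, the part of $M$ on the side of $P_s$ away from $P$ is bounded. So is the part of $W$ on that side, by Proposition 2.

Perform Alexandrov reflection in these planes. A first contact at some $s\ne0$ would make $M$ symmetric in $P_s$, and hence compact. So the reflection reaches $P$ from both sides, and $M$ is symmetric in $P$.

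With two ends, there is a geodesic whose endpoints include $\partial_\infty M$. The argument applies to every plane containing this geodesic, so $M$ is rotational. ∎

*Remark 2.* For $H=1$, [CHR] goes on to show that each annular end is asymptotic to a rotational one. This cannot be expected under the inequalities (1), which allow many perturbations of a cylinder. We have not proved it for the general equation (2).

## Appendix: Mean curvature one embeddings of $\mathbb R^n$

**Theorem 6.** *For every $n\ge3$ there is a properly embedded hypersurface of $\mathbb H^{n+1}$, diffeomorphic to $\mathbb R^n$, that has mean curvature one and is not a horosphere.*

*Proof.* In coordinates about a totally geodesic $\mathbb H^{n-1}$, the metric is
$$dr^2+\sinh^2r\,d\phi^2+\cosh^2r\,\big(ds^2+\cosh^2s\;g_{\mathbb H^{n-2}}\big).$$
Consider hypersurfaces invariant under rotations in $\phi$ and isometries of $\mathbb H^{n-2}$. Parametrize the profile curve by arc length, with
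$$r'=\sin\alpha,\qquad s'=\frac{\cos\alpha}{\cosh r}.$$
For the normal whose $\partial_r$ component is $-\cos\alpha$, the principal curvatures are
$$-\alpha'+\tanh r\cos\alpha,\qquad\coth r\cos\alpha,\qquad\tanh r\cos\alpha-\frac{\tanh s\,\sin\alpha}{\cosh r},$$
the last with multiplicity $n-2$. Their sum equals $n$ when
$$\alpha'=\big(\coth r+(n-1)\tanh r\big)\cos\alpha-(n-2)\frac{\tanh s\,\sin\alpha}{\cosh r}-n .$$

Take the solution that leaves the axis $r=0$ orthogonally at a point $s=s_0>0$. Its local existence, and the smoothness of the hypersurface at the axis, are standard for rotational solutions of the mean curvature equation. Define
$$J=\sinh r\,\cosh^{n-1}r\,\cos\alpha-\cosh^nr+1 .$$
Then $J=0$ at the axis, and
$$J'=(n-2)\sinh r\,\cosh^{n-2}r\,\tanh s\,\sin^2\alpha .$$

So $J$ becomes positive at once, and it is nondecreasing as long as $s>0$. On the other hand, $J>0$ forces $\cos\alpha>0$, so that $s$ increases. Thus $s\geq s_0$ throughout, and after an initial interval we have $J\ge J_0>0$. It follows that
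$$\sinh r\,\cosh^{n-1}r\,\cos\alpha\ge J_0,\qquad e^{-r}\cosh^{n-1}r<1 .$$
Since $n\ge3$, the second inequality bounds $r$ from above. The first then bounds $r$ and $\cos\alpha$ away from zero.

The solution therefore exists for all time. Its profile is a graph over $[s_0,\infty)$, with $r$ bounded and positive for $s>s_0$. The hypersurface it generates is properly embedded and diffeomorphic to $\mathbb R^2\times\mathbb H^{n-2}$. Its asymptotic boundary is a closed hemisphere of $\partial_\infty\mathbb H^{n-1}$, which is an arc when $n=3$. So it is not a horosphere. ∎
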